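\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Fm}{\mathbb F}
\newcommand{\Am}{\mathbb A}
\newcommand{\OC}{\mathcal O}
\newcommand{\UC}{\mathcal U}
\newcommand{\FC}{\mathcal F}
\newcommand{\RC}{\mathcal R}
\newcommand{\PC}{\mathcal P}
\newcommand{\EC}{\mathcal E}
\newcommand{\QC}{\mathcal Q}
\newcommand{\SC}{\mathcal S}
\newcommand{\MC}{\mathcal M}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\gl}{\mathfrak{gl}}
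\newcommand{\bo}{\mathfrak b}
\newcommand{\no}{\mathfrak n}
\newcommand{\mf}{\mathfrak m}
\newcommand{\pf}{\mathfrak p}
\newcommand{\gt}{\widetilde{\mathfrak g}}

\title[Mod $l$ multiplicities for division algebras]{Mod $l$ multiplicities for unitary groups of division algebras: the limit case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ribet found that mod $l$ multiplicity one fails for Shimura curves, and Manning showed that the multiplicity is an explicit power of $2$. We solve the corresponding problem in every rank $n$, for unitary groups ramified at division algebras of invariant $\pm1/n$, when $q_v\equiv1 \bmod l$ and the residual representation is unramified at these places $v$. In minimal level and for large image, the multiplicity is the product over $v$ of the number of Jordan blocks of Frobenius.
\end{abstract}

\maketitle
\tableofcontents

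\section{Introduction}

\subsection{Multiplicity one and its failure}

By results going back to Mazur, an irreducible mod $l$ Galois representation usually occurs at most once in the Jacobian of a modular curve. Diamond \cite{Di} and Fujiwara explained this through patching: the patched module is maximal Cohen--Macaulay, so it is free when the local deformation rings are regular.

For Shimura curves, Ribet \cite{Ri} discovered that the multiplicity can be $2$. The cause is a singularity of the Steinberg deformation ring, at a prime $v$ of the discriminant where $q_v\equiv1\bmod l$ and the residual representation is scalar. Manning \cite{Ma1} proved that in minimal level the multiplicity is $2^k$, where $k$ is the number of such primes. His argument has two parts:
\begin{itemize}
\item the patched module is self-dual, which determines its divisor class;
\item the deformation ring is explicit, so that one can count the generators of the module in that class.
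\end{itemize}

\subsection{The problem in higher rank}

The conjectures of \cite{Zh} and \cite{EGH} predict that in any rank the patched module is a tensor product of local modules. One would like to prove this, to identify the factors, and to compute the multiplicity. For a division algebra of degree $n\ge3$ both parts of Manning's argument break down.

\emph{First}, such an algebra is not isomorphic to its opposite, and the self-duality is lost. For this reason the multiplicity theorem of \cite{Ma2} is confined to $M_2(D)$, with $D$ a quaternion algebra. It also assumes that the ramified primes are banal.

\emph{Second}, when $q_v\equiv 1\bmod l$ the special fibre of the Steinberg ring is modelled on the variety of pairs of commuting nilpotent matrices. Funck and Shotton \cite{FS} showed for $n=3$ that it is Cohen--Macaulay and computed its class group. They were left with three candidates for the patched module, and did not conjecture a value for the multiplicity.

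\subsection{Main results}

Let $n\ge3$. Let $F=F^+E$, with $F^+$ totally real and $E$ imaginary quadratic, and suppose that $F/F^+$ is unramified at all finite places. Let $\Sigma=\{v_1,\dots,v_s\}$, $s\geq 1$, be a set of places of $F$ above distinct primes split in $E$. We write $q_v$ for the order of the residue field at $v$. Let $G/F^+$ be the unitary group, attached to a division algebra of degree $n$ over $F$, with the following local forms, cf.\ \S\ref{s:groups}.
\begin{itemize}
\item At the place below $v_j$ it is $D_j^\times$, where $D_j/F_{v_j}$ is a division algebra of invariant $\pm1/n$. The signs are arbitrary.
\item It is quasi-split at the other finite places.
\item It is compact at infinity, except for one factor $U(1,n-1)$ when $s$ is odd.
\end{itemize}
Let $K$ be a level which is $\OC_{D_j}^\times$ at $v_j$ and hyperspecial elsewhere. Put
$$\Sh=G(F^+)\backslash\bigl(\mathcal D\times G(\Am^\infty_{F^+})\bigr)/K,$$
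where $\mathcal D$ is the symmetric space, of complex dimension $d$. For $s$ even, $\Sh$ is a finite set and $d=0$. For $s$ odd it is a Kottwitz--Harris--Taylor Shimura variety and $d=n-1$.

\begin{nota}
Let $O$ be the ring of integers of a large enough finite extension of $\mathbb Q_l$, with uniformizer $\varpi$ and residue field $\Fm$. Given $\bar r:G_F\to\GL_n(\Fm)$, we denote by $\mf$ the corresponding maximal ideal of the algebra of unramified Hecke operators at split places.
\end{nota}

\begin{thm}\label{t:main}
Suppose that
\begin{itemize}
\item $l>2(n+1)$ is split in $E$ and unramified in $F$, and $q_v\equiv1\bmod l$ for $v\in\Sigma$;
\item $\bar r$ comes from a conjugate self-dual cuspidal representation of $\GL_n(\Am_F)$, cohomological for trivial coefficients and unramified outside $\Sigma\cup\Sigma^c$;
\item $\SL_n(\Fm_0)\subset\bar r(G_F)\subset\Fm^\times\GL_n(\Fm_0)$ for some subfield $\Fm_0\subset\Fm$;
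\item for $v\in\Sigma$, $\bar r$ is unramified at $v$ and $\bar r(\Frob_v)$ has a single eigenvalue.
\end{itemize}
Let $\nu_v$ be the number of Jordan blocks of $\bar r(\Frob_v)$. Then
$$\dim_\Fm H^d(\Sh,\Fm)[\mf]=\begin{cases}\prod_{v\in\Sigma}\nu_v& \text{if $s$ is even},\\ n\prod_{v\in\Sigma}\nu_v&\text{if $s$ is odd}.\end{cases}$$
\end{thm}

\begin{itemize}
\item For $s$ odd the factor $n$ is the dimension of the Galois representation, so the multiplicity is $\prod\nu_v$ in both cases. It is $1$ exactly when every $\bar r(\Frob_v)$ is regular, and it is $n^s$ when all of them are scalar.
\item The condition on eigenvalues is necessary for the space to be non zero. Starting from $\bar r$ automorphic of level one, Chebotarev's theorem provides places with any prescribed $\nu_v\in\{1,\dots,n\}$.
\item For $n=3,4,6$ every local division algebra of degree $n$ has invariant $\pm1/n$. We do not treat the other invariants, nor places where $\bar r$ ramifies or $q_v\not\equiv1$.
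\end{itemize}

We in fact determine the patched module. On the Steinberg component $X$ of the space of pairs $(\Phi,N)$ with $\Phi N=qN\Phi$, let $\PC^+$ be the image of the matrix $N^{n-1}$ and $\PC^-$ the image of its transpose.

\begin{thm}\label{t:patched}
Under the same hypotheses, the patched module of $\Sh$ is the pullback of an external tensor product $\boxtimes_{v\in\Sigma}\PC_v^{\pm}$. For $s$ odd we mean the patched multiplicity space of the Galois representation.
\end{thm}

For $n=3$ this identifies the module left undetermined in \cite{FS}. The proof has three steps.

(a) We show that $\PC^\pm$ is maximal Cohen--Macaulay, cf.\ theorem \ref{t:local}. We use the derived flag commuting variety of Negu\c t \cite{Ne}; see also \cite{PT}, and \cite{XM} for its relation to Hodge modules in characteristic zero. The main point is to show that a certain direct image is generated by its $n$ tautological sections. We filter it by residues, and bound the graded parts with the tilting bundle of \cite{BM} and with Bott's theorem. This use of the tilting bundle is due to Propp \cite{Pr} in characteristic zero. Related results on the whole commuting scheme are proved in \cite{Gi} and \cite{SY}; we do not use them.

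(b) For the unitary group of $M_n(F)$, where self-duality does hold, we prove that the Steinberg quotient of the patched module has trivial divisor class. This follows the method of \cite{Ma1}. The extra ingredients are a form of Ihara's lemma in codimension one and the absence of classes of order two.

(c) We add the places of $\Sigma$ one at a time, passing alternately from a Shimura set to a Shimura variety and back. At each step the set is the deepest stratum of a semistable model of the variety, and $N^{n-1}$ factors through it. This replaces the missing duality. For curves the idea is Ribet's \cite{Ri}, and it is combined with patching in \cite{MS}. In higher rank, the supersingular locus, typicity and integral monodromy are used together by Boyer \cite{Bo2}.

\section{Preliminaries}

Until the end of \S\ref{s:gen}, and except in \S\ref{s:groups}, we work over an algebraically closed field $\Bbbk$ of characteristic $l>2n$. All ranks are at most $n$.

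\subsection{Koszul complexes and the Hall product}

For a section $\sigma$ of a vector bundle $W$, we write $\Kos(W,\sigma)=\Lambda^\bullet W^\vee$ for the Koszul algebra, placed in degrees $\le0$.

\begin{lem}\label{l:gysin}
Let $\phi:W\to W'$ be a map of bundles of the same rank, with $\det W\simeq\det W'$, and let $\sigma'=\phi(\sigma)$. There is a $\Kos(W',\sigma')$-linear map $\gamma:\Kos(W,\sigma)\to\Kos(W',\sigma')$ which is $\det\phi$ in degree $0$. Its composite with the algebra map $\Lambda^\bullet\phi^\vee$ is multiplication by $\det\phi$.
\end{lem}

\begin{proof}
Take the transpose of $\Lambda^\bullet\phi^\vee$ for the self-dualities of the two Koszul complexes. The last assertion is the Laplace expansion.
\end{proof}

\begin{lem}\label{l:cm}
Let $A,A'$ be bounded coherent complexes on a smooth variety, in degrees $\le0$, with supports of dimension $\le e$. If the Grothendieck dual of $A$ is $A'[e]$, then $A$ and $A'$ are Cohen--Macaulay sheaves of dimension $e$.
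\end{lem}

\begin{proof}
The dual of a complex in degrees $\le0$ with support of dimension $\le e$ lies in degrees $\ge-e$. So $A'$ is a sheaf, and so is $A$ by symmetry. A sheaf whose dual lies in the single degree $-e$ is Cohen--Macaulay of dimension $e$.
\end{proof}

Let $\MC_m$ be the derived stack of commuting pairs $(x,y)\in\gl_m^2$ modulo $\GL_m$. A complex on $\MC_m$ is an equivariant dg module over $\OC_m:=\Kos(\gl_m,[x,y])$. Ours are bounded above with coherent cohomology. We denote by $V$ the standard representation.

Replacing $\gl_{a+b}$ by the stabilizer of a subspace of codimension $a$ gives a correspondence
$$\MC_a\times\MC_b\xleftarrow{\ f\ }\MC_{a,b}\xrightarrow{\ g\ }\MC_{a+b}.$$
The \emph{Hall product} is $A*B=Rg_*Lf^*(A\boxtimes B)$, where the first factor lives on the quotient. It is associative, cf.\ \cite{PT}, and it raises upper bounds on degrees by at most $ab$.

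We say that a complex is \emph{built from} a family of objects if it has an exhaustive increasing filtration whose graded parts are shifts $A[i]$, $i\ge0$, of these objects, with finitely many parts for each $i$.

\begin{nota}
For a flag $V=V_0\supset\dots\supset V_m=0$, put $L_i=V_{i-1}/V_i$ and $\OC(\lambda)=\bigotimes L_i^{\lambda_i}$. Let $(e_i)$ be the basis of $\mathbb Z^m$ and $\theta=e_1-e_m$. Let $\bo$ be the bundle of endomorphisms preserving the flag, and $\no$ its nilradical. Let $\gt$ be the total space of $\bo$, and $x_i$ the eigenvalue of $x\in\bo$ on $L_i$. We define two complexes on $\MC_m$:
\begin{itemize}
\item $\UC_m$ is the structure sheaf of the smooth substack $\{y=0\}=\gl_m/\GL_m$;
\item $\RC_m(\lambda)$ is the derived direct image of $\OC(\lambda)$ under $\gt\to\gl_m=\{y=0\}$.
\end{itemize}
In rank one we write $A(i)$ for $A\otimes V^{\otimes i}$.
\end{nota}

Recall that $R\Gamma(\gt,\OC)=\Bbbk[\gl_m]\otimes_{\Bbbk[x_1,\dots,x_m]^{S_m}}\Bbbk[x_1,\dots,x_m]$. With $\Delta=\prod_{i<j}(x_i-x_j)$, we therefore have a $\Bbbk[\gl_m]$-linear map
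$$\partial:\Bbbk[\gt]\to\Bbbk[\gl_m],\qquad\partial f=\Delta^{-1}\sum_{w\in S_m}\mathrm{sgn}(w)\,w(f).$$

\begin{lem}\label{l:R}
The complexes $\RC_m(0)$, $\RC_m(e_1)$, $\RC_m(-e_m)$ are direct sums of copies of $\UC_m$, $V\otimes\UC_m$, $V^\vee\otimes\UC_m$ respectively. The complex $\RC_m(\theta)$ lies in degrees $\le m-1$.
\end{lem}

\begin{proof}
The first case was just recalled. For $e_1$, forget the flag except for $V_1$. By the first case in rank $m-1$, we get copies of $\OC(1)$ on $\{xV_1\subset V_1\}\subset\mathbb P^{m-1}\times\gl_m$. This sheaf has a Koszul resolution by the $\Omega^a_{\mathbb P^{m-1}}(1)$, whose only cohomology is $H^0(\OC(1))=V$. The case $-e_m$ is symmetric. For $\theta$, forget the flag except for $L_m$. By the case $e_1$ we get a sheaf on $\mathbb P^{m-1}\times\gl_m$, whence the bound.
\end{proof}

\subsection{The exotic $t$-structure}

We use the following results of Bezrukavnikov and Mirkovi\'c, valid in characteristic greater than $m$; see theorem 1.5.1 and \S\S1.3--1.8, 2.3 of \cite{BM}.
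\begin{itemize}
\item There is an $\SL_m$-equivariant tilting generator $\EC$ on $\gt$, which is a vector bundle. We give $D^b(\gt)$ the $t$-structure for which $R\Hom(\EC,-)$ is exact.
\item The extended affine braid group acts on $D^b(\gt)$, and the Bernstein element $\Theta_\lambda$ acts by $-\otimes\OC(\lambda)$.
\item The canonical lifts $T_w$ of elements of the extended affine Weyl group are right exact. For a simple reflection, $T_i^{-1}$ is the fibre of a map from an exact functor to the identity, so it sends $D^{\le0}$ to $D^{\le1}$.
\end{itemize}

\begin{prop}\label{p:tilt}
Let $\lambda$ be $0$, $e_a$, $-e_b$ or $e_a-e_b$, and let $t$ be respectively $0$, $a-1$, $m-b$ or $a-1+m-b$. Then $\OC_1(\lambda_1)*\dots*\OC_1(\lambda_m)$ lies in degrees $\le t$. The same holds if some of the $\OC_1$ are replaced by $\UC_1$.
\end{prop}

\begin{proof}
We have $\Theta_{e_a}=T_{a-1}^{-1}\cdots T_1^{-1}\Theta_{e_1}T_1^{-1}\cdots T_{a-1}^{-1}$. Moreover $\Theta_{e_1}=T_1\cdots T_{m-1}T_\omega$ with $\omega$ of length zero, or the reversed word in the opposite convention. The inverses on one side cancel, so $\Theta_{e_a}$ sends $D^{\le0}$ to $D^{\le a-1}$. The case $-e_b$ is symmetric. Hence $\mathrm{Ext}^{i}(\EC,\EC(\lambda))=0$ for $i>t$.

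Since $\EC^\vee\boxtimes\EC$ is a tilting generator on $\gt\times\gt$, the sheaf $\OC(\lambda)$ on the diagonal is quasi-isomorphic to a complex of sums of copies of $\EC^\vee\boxtimes\EC$ in degrees $\le t$. Pull it back along
$$\GL_m\times\gt\to\gt\times\gt,\qquad(x,z)\mapsto(z,xz).$$
After the finite flat cover $\SL_m\times\mathbb G_m\to\GL_m$, equivariance turns the terms into sums of copies of $\OC\boxtimes(\EC^\vee\otimes\EC)$, which has no higher cohomology. So the cohomology of the pullback lies in degrees $\le t$.

Write $z=(V_\bullet,y)$. The condition that $x$ fix $V_\bullet$ is transversal, and the remaining condition is the vanishing of the section $xyx^{-1}-y=[x,y]x^{-1}$ of $\bo$. The pullback thus computes our Hall product on the open set where $x$ is invertible. The translates of this open set by $x\mapsto x+c$ cover $\MC_m$. Finally $\UC_1=\Bbbk[x]$ has a free resolution over $\OC_1$, so it is built from $\OC_1$.
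\end{proof}

\subsection{A chain of unitary groups}\label{s:groups}

Let $G_0$ be the unitary group of the form $\sum z_iz_i^c$ on $F^n$. It is quasi-split at all finite places. For $1\le j\le s$, let $G_j$ be the inner form which is $D_i^\times$ at $v_i$ for $i\le j$, has signature $(1,n-1)$ at one fixed real place if $j$ is odd, and agrees with $G_0$ elsewhere. The only obstruction to its existence is a parity when $n$ is even, cf.\ \cite[I.7]{HT}, and it vanishes here. Thus $G_s=G$.

The level $K_j$ is $\OC_{D_i}^\times$ at $v_i$ for $i\le j$, Iwahori at $v_i$ for $i>j$, and equal to $K$ elsewhere. The groups $G_j$ and $G_{j+1}$ are identified away from $v_{j+1}$ by the uniformizations recalled in \S\ref{s:mono}. We obtain spaces $\Sh_j$ of dimension $d_j$, and we put
$$H_j=H^{d_j}(\Sh_j,O)_\mf.$$

The space $\Sh_j$ is also the one attached to the similitude group over $\mathbb Q$, in a level with similitude factors $\widehat{\mathbb Z}^\times$. This follows from $\Am_{\mathbb Q}^{\infty,\times}=\mathbb Q_{>0}\times\widehat{\mathbb Z}^\times$ and the Hasse principle for hermitian forms. So for $j$ odd it is one of the varieties of \cite{HT}, defined over $F$.

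Since $[F(\zeta_l):F]=l-1>n$, the group $G_j(F^+)$ has no element of order $l$. When a neat level is needed, we impose full level at an auxiliary split place $w$ of large residue characteristic with $l\nmid\sharp\GL_n(\Fm_{q_w})$, and then take invariants, which is exact. We leave this implicit.

\section{Filtrations on the commuting stack}

\subsection{Two vanishing results}

\begin{lem}\label{l:summand}
The sheaf $\UC_k$ is a direct summand of $\UC_1^{*k}$.
\end{lem}

\begin{proof}
The complex $\UC_1^{*k}$ is the direct image of $\Kos(\no,[x,y])$ from the smooth variety $A=\{(V_\bullet,x\in\bo,y\in\no)\}$. As $\omega_A\otimes\det\no$ is trivial, it is self-dual with shift $k^2$. It is supported on commuting pairs with $y$ nilpotent. These form a variety of dimension $k^2$, because there are finitely many nilpotent orbits. By proposition \ref{p:tilt} and lemma \ref{l:cm}, $\UC_1^{*k}$ is a sheaf. It therefore suffices to split off $\UC_k$ as an equivariant $\Bbbk[\gl_k^2]$-module.

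Apply lemma \ref{l:gysin} to $\mathrm{ad}\,x:\no\to\no$ and the section $y$. We get maps $\RC_k(0)\to\UC_1^{*k}\to\RC_k(0)$ with composite $\pm\Delta$. Compose them with the unit $\UC_k\to\RC_k(0)$ and with $\partial$. The resulting endomorphism of $\UC_k$ is $\pm k!$, which is invertible.
\end{proof}

\begin{cor}\label{c:bound}
Consider a product $A_1*\dots*A_r$, where $A_i$, of rank $k_i$, is either $\UC_{k_i}$ or $\OC_1$. It lies in degrees $\le0$. Tensoring $A_1$ with $V$ adds at most $k_1-1$ to this bound, and tensoring $A_r$ with $V^\vee$ adds at most $k_r-1$. If $r\ge2$ both may be done at once.
\end{cor}

\begin{proof}
By lemma \ref{l:summand} we may replace $\UC_k$ by $\UC_1^{*k}$. Filter $V$ and $V^\vee$ by the flag and apply proposition \ref{p:tilt}.
\end{proof}

This bound will give the Cohen--Macaulay property, but it is one degree too weak to control generators. The missing degree comes from the next lemma.

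\begin{lem}\label{l:bott}
For $1\le k\le m$, the complex $(V\otimes\UC_k)*\OC_{m-k}$ lies in degrees $\le0$. For $k=1$ its $H^0$ is generated over $\Bbbk[\gl_m^2]$ by the tautological sections $V=\Bbbk^m$.
\end{lem}

\begin{proof}
Let $0\to\SC\to V\to\QC\to0$ be the universal sequence on the Grassmannian of quotients of rank $k$. The conditions $x\SC\subset\SC$ and $yV\subset\SC$ cut out a smooth subvariety of $\mathrm{Gr}\times\gl_m^2$ by a regular section. Our complex is the direct image of $\QC\otimes\Kos(\mathcal Hom(V,\SC),[x,y])$ from this subvariety. It is therefore filtered by the cohomology of the bundles
$$\QC\otimes\Lambda^a(\SC\otimes\QC^\vee)\otimes\Lambda^b(V\otimes\QC^\vee)\otimes\Lambda^c(V\otimes\SC^\vee)\,[a+b+c],$$
tensored with $\Bbbk[\gl_m^2]$.

After adding $(m-1,\dots,0)$, the weights of these bundles, with $V$ regarded as a multiplicity space, have entries in $[-m,m]$. Since $l>2m$, their composition factors and the cohomology of these factors are as in characteristic zero, by \cite[II.5.5, II.5.6]{Ja}. Write the highest weight of a factor as $(-\mu_k,\dots,-\mu_1;\lambda_1,\dots,\lambda_{m-k})$. By Bott's theorem it has cohomology at most in degree $\sharp I$, where
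$$I=\{(i,j):\ \mu_i+\lambda_j\ge i+j\}.$$
The Cauchy and Littlewood--Richardson rules give a partition $\kappa$ of $a$, and a partition $\eta$ of $a+b$ containing the transpose of $\kappa$, such that $\lambda_j\le\kappa_j$ and $\mu_i\le\eta_i$. If $j>\eta_i$, then $\kappa_j<i$, and so $(i,j)\notin I$. Thus $\sharp I\le a+b$, which is the first claim.

Let $k=1$. A contribution to degree $0$ requires $c=0$ and $\sharp I=a+b$. Here $\mu_1=a+b-1$ and $\lambda_j\le1$, so $(1,a+b)\notin I$. This forces $a=b=0$, and the only contribution is $H^0(\QC)=V$.
\end{proof}

\subsection{The residue filtration}

For $z\in\no$, let $z_i:L_i\to L_{i+1}$ be the induced map. On $A=\{(V_\bullet,x\in\bo,y\in\no)\}$ we have $[x,y]_i=(x_{i+1}-x_i)y_i$. For $1\le k\le m$, let $A_k\subset A$ be the smooth subvariety $y_1=\dots=y_{k-1}=0$. For $j\in\{k,k+1\}$, consider on $A_k$ the vector bundle
$$W_{k,j}=\bigl\{(z,(t_i)_{j\le i<m}):\ z\in\no,\ \ z_i=0\text{ for }i<k,\ \ z_i=t_iy_i\text{ for }i\ge j\bigr\}.$$
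It has the section $([x,y],(x_{i+1}-x_i)_i)$. Through the map $(z,t)\mapsto z$, its Koszul complex is an $\OC_m$-algebra.

\begin{defin}
Let $\FC_m(\lambda)$ be the derived direct image of $\Kos(W_{1,1})\otimes\OC(\lambda)$ on $\MC_m$. We let $\FC_0$ be the unit of the Hall product.
\end{defin}

The functions $x_{i+1}-x_i$ form a regular sequence. So $\FC_m(\lambda)$ is also the direct image of
\begin{equation}\label{e:red}
\Kos([\no,\no],[x,y])\otimes\OC(\lambda)\quad\text{on}\quad\{(V_\bullet,\ x\in\Bbbk+\no,\ y\in\no)\}.
\end{equation}

\begin{prop}\label{p:filt}
The complex $\FC_m(\lambda)$ has an increasing filtration with graded parts
$$\RC_k(\lambda_1,\dots,\lambda_k)*\FC_{m-k}(\lambda_{k+1},\dots,\lambda_m)\,[k-1],\qquad k=1,\dots,m.$$
\end{prop}

\begin{proof}
For $k<m$, forgetting $t_k$ gives a map $W_{k,k}\to W_{k,k+1}$. In local bases, its dual sends $z_k$ to $y_kt_k$ and fixes the other basis vectors. Over $A_{k+1}$ we have $W_{k,k}=W_{k+1,k+1}\oplus\OC$, the last coordinate being $t_k$. Restricting to $A_{k+1}$ and taking the coefficient of $t_k$ thus gives an exact sequence of equivariant $\OC_m$-modules
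$$0\to\Kos(W_{k,k+1})\to\Kos(W_{k,k})\to\Kos(W_{k+1,k+1})[1]\to0.$$
The bundle $W_{k,k+1}$ is an extension, by $\mathcal Hom(V/V_k,V_k)$, of the bundle $W_{1,1}$ attached to $V_k$. On $V/V_k$ we have $y=0$, an $x$-stable flag, and no equation. By base change, the direct image of $\Kos(W_{k,k+1})\otimes\OC(\lambda)$ is the stated Hall product. The last part comes from $A_m=\gt$ and $W_{m,m}=0$.
\end{proof}

Let $C_m$ be the reduced variety of commuting pairs $(x,y)$ where $y$ is nilpotent and $x$ has a single eigenvalue. It is irreducible of dimension $m^2$ by \cite{Ba}, \cite{Pre}. Over the open set where $x$ or $y$ is regular, the flag is unique. The section in (\ref{e:red}) is transversal there, since a regular element of $\no$ brackets $\no$ onto $[\no,\no]$. So $\FC_m(\lambda)$ is a line bundle on this open subset of $C_m$.

\begin{prop}\label{p:cm}
For $\lambda\in\{0,e_1,-e_m,\theta\}$, the complex $\FC_m(\lambda)$ is a maximal Cohen--Macaulay sheaf of rank one on $C_m$.
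\end{prop}

\begin{proof}
Iterating proposition \ref{p:filt}, we filter $\FC_m(\lambda)$ by products $\RC_{k_1}*\dots*\RC_{k_r}$, twisted according to $\lambda$ and shifted by $\sum(k_i-1)$. By lemma \ref{l:R} and corollary \ref{c:bound} they lie in degrees $\le0$.

The zero locus in (\ref{e:red}) has virtual dimension $m^2$. Its virtual canonical bundle is
$$\det\no\otimes(\det\no)^{-2}\otimes\det[\no,\no]=\OC(\theta).$$
So the dual of $\FC_m(\lambda)$ is $\FC_m(\theta-\lambda)[m^2]$. Our set of weights is stable under $\lambda\mapsto\theta-\lambda$, and lemma \ref{l:cm} applies. The resulting sheaf has no embedded points and is generically a line bundle on $C_m$, so it is a module over the reduced variety.
\end{proof}

\subsection{Generation by tautological sections}\label{s:gen}

Restriction of functions gives a map $\mathrm{res}:\OC_1^{*m}\to\UC_1^{*m}\to\FC_m(0)$.

\begin{lem}\label{l:trace}
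The map $\mathrm{res}$ factors through the unit $\OC_m\to\FC_m(0)$.
\end{lem}

\begin{proof}
On $\{(V_\bullet,x\in\bo,y\in\gl_m)\}$ consider the bundle
$$W=\{(u,z)\in\gl_m/\bo\oplus\gl_m:\ [x,u]=z\bmod\bo\},$$
with its section $(y\bmod\bo,[x,y])$. It is an extension of $\gl_m/\bo$ by $\bo$, and the section $y\bmod\bo$ is regular. So the direct image of its Koszul complex is $\OC_1^{*m}$. The projection $W\to\gl_m$ has determinant $\pm\Delta$. Lemma \ref{l:gysin} then gives a morphism on $\MC_m$
$$\tau:\OC_1^{*m}\xrightarrow{\ \gamma\ }\OC_m\otimes_{\Bbbk[\gl_m]}\Bbbk[\gt]\xrightarrow{\ \partial\ }\OC_m.$$

We claim that $\tau$ followed by the unit is $\pm m!\,\mathrm{res}$. The source lies in degrees $\le0$ and the target is a torsion free sheaf on $C_m$. So it suffices to check this on $H^0$, at the points of $C_m$ where $x$ is regular. When $x$ is regular, any $y$ commuting with it is a polynomial in $x$ and preserves every $x$-stable flag. The source and target of $\gamma$ then have the same $H^0$, and $\tau(f)=\pm\partial(\Delta f)=\pm\sum_ww(f)$. Above a point of $C_m$ there is only one such flag, so the sum is $m!f$.
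\end{proof}

\begin{prop}\label{p:gen}
We have $\FC_m(0)=\OC_{C_m}$, and the tautological map $V\otimes\OC_{C_m}\to\FC_m(e_1)$ is surjective.
\end{prop}

\begin{proof}
The cone of $\OC_1\to\UC_1$ is built from $\OC_1[1]$. Together with proposition \ref{p:filt}, this shows that in any rank the cone of $\mathrm{res}$ is built from objects $B[1]$, where $B$ is a product of factors $\UC_i$ and $\OC_1$. By corollary \ref{c:bound}, $\mathrm{res}$ is surjective on $H^0$. Lemma \ref{l:trace} then shows that $\FC_m(0)$ is generated by $1$, which is the first claim.

Put $B_k=(V\otimes\UC_k)*\FC_{m-k}(0)$. By corollary \ref{c:bound}, $B_k$ lies in degrees $\le k-1$, and the cone of
$$(V\otimes\UC_k)*\OC_1^{*(m-k)}\longrightarrow B_k$$
lies in degrees $\le k-2$. So this map is surjective on $H^{k-1}$. By lemma \ref{l:trace} it factors through $(V\otimes\UC_k)*\OC_{m-k}$. Lemma \ref{l:bott} now shows that
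\begin{itemize}
\item $H^0(B_1)$ is generated by $V$;
\item for $k\ge2$ we have $H^{k-1}(B_k)=0$, so $B_k[k-1]$ lies in degrees $\le-1$.
\end{itemize}
By proposition \ref{p:filt} and lemma \ref{l:R}, the cone of $B_1\to\FC_m(e_1)$ is filtered by copies of the $B_k[k-1]$ with $k\ge2$. Hence $H^0(B_1)\to\FC_m(e_1)$ is surjective.
\end{proof}

\subsection{The Steinberg component}

Let $q>1$ be an integer with $q\equiv1\bmod l$. Let $X^{\mathrm{un}}\subset\GL_n\times\gl_n$ be the reduced $O$-flat scheme of pairs $(\Phi,N)$ with $N$ nilpotent and $\Phi N=qN\Phi$. Let $X\subset X^{\mathrm{un}}$ be the closure of the part of the generic fibre where $N$ is regular. On $X$, the eigenvalues of $\Phi$ are $\alpha,\alpha q,\dots,\alpha q^{n-1}$, where $\alpha=\mathrm{tr}\,\Phi/(1+q+\dots+q^{n-1})$.

Let $X^\circ\subset X$ be the open set where $l$ is invertible or $N$ is regular. It carries a canonical flag, with $\Phi$ acting on $L_i$ by $\alpha q^{i-1}$. The generic fibre is $\mathbb G_m\times(\GL_n\times^T\Am^{n-1})$, where $T$ is the diagonal torus and the coordinates on $\Am^{n-1}$ are the maps $N_i:L_i\to L_{i+1}$. Let $Z_i$ be the divisor $N_i=0$, and $Z=\sum Z_i$. On $X^\circ$ the matrix $N^{n-1}$ factors as
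\begin{equation}\label{e:fact}
V\twoheadrightarrow L_1\longrightarrow L_n\hookrightarrow V,
\end{equation}
and the middle map has divisor $Z$.

\begin{thm}\label{t:local}
Suppose that $l>2n$.
\begin{itemize}
\item[(i)] The scheme $X$ is normal and Cohen--Macaulay. Its geometric special fibre is the open subset of $C_n$ where $x=\Phi$ is invertible.
\item[(ii)] The sheaves $\PC^\pm$ are maximal Cohen--Macaulay. They restrict to $L_1$ and $L_n^{-1}$ on $X^\circ$, and the canonical class is $[\PC^+]+[\PC^-]=-Z$.
\item[(iii)] The fibre of $\PC^+$ at a point of the special fibre is $V/((\Phi-\alpha)V+NV)$. In particular, at a point $(\Phi,0)$ the fibres of $\PC^\pm$ have dimension equal to the number of Jordan blocks of $\Phi$.
\end{itemize}
\end{thm}

\begin{proof}
Consider the smooth $O$-scheme of $(V_\bullet,\alpha,\Phi,N)$ with $\alpha$ invertible, $N\in\no$, and $\Phi\in\bo$ acting on $L_i$ by $\alpha q^{i-1}$. On it, $\Phi N-qN\Phi$ is a section of $[\no,\no]$. Let $\FC_O(\lambda)$ be the direct image of its Koszul complex twisted by $\OC(\lambda)$. Where $l$ is invertible or $N$ is regular, the section is transversal and its zero locus is $X^\circ$.

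The derived reduction of $\FC_O(\lambda)$ modulo $\varpi$ is $\FC_n(\lambda)$, by (\ref{e:red}). For the four weights of proposition \ref{p:cm}, Nakayama's lemma shows that $\FC_O(\lambda)$ is an $O$-flat Cohen--Macaulay sheaf. By proposition \ref{p:gen}, $\FC_O(0)$ is generated by $1$, so it equals $\OC_X$. As $X$ has smooth generic fibre and reduced special fibre, it is normal. This proves (i), and shows that $X\setminus X^\circ$ has codimension $\ge2$.

Likewise $\FC_O(e_1)$ is a torsion free quotient of $V\otimes\OC_X$. Generically the kernel is $\ker N^{n-1}$, so $\FC_O(e_1)=\PC^+$. The involution $(\Phi,N)\mapsto({}^t\Phi^{-1},-{}^tN)$ exchanges $\PC^+$ and $\PC^-$. Duality gives $\omega_X=\FC_O(\theta)$, and (ii) follows from (\ref{e:fact}).

The map $V\otimes\OC_X\to\PC^+$ kills the images of $\Phi-\alpha$ and $N$, since it does so generically. Conversely, at a geometric point of the special fibre, let $V_1$ be a hyperplane containing these images. It extends to a flag stable under $\Phi$ and $N$. Evaluation at this flag shows that $V\to V/V_1$ factors through the fibre of $\FC_O(e_1)$. Intersecting over all such $V_1$ gives (iii).
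\end{proof}

\subsection{Divisor classes of order two}

\begin{prop}\label{p:two}
Let $\mathbf X$ be a product over $O$ of an affine space and of finitely many schemes $X$, for various $q\equiv 1 \bmod l$. Let $R$ be its completed local ring at a point of $\mathbf X(\Fm)$ where every $N$ is zero. Then the divisor class group of $R$ has no element of order two.
\end{prop}

\begin{proof}
Let $\mathbf Y\subset\mathbf X$ be the reduced subscheme where every $N$ is zero, with inclusion $i$ and projection $p:\mathbf X\to\mathbf Y$. Its non trivial factors are the schemes of $(\alpha,\Phi)$ where $\Phi$ has characteristic polynomial $\prod_j(T-\alpha q^j)$. So $\mathbf Y$ is a flat local complete intersection over $O$. Let $\mathbf Y'\subset\mathbf Y$ be the smooth open set where every $\Phi$ is regular. Its complement lies in the special fibre and has codimension two there. It therefore has codimension three in $\mathbf Y$.

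For $\Phi$ regular, the linear equations $\Phi N=qN\Phi$, $\mathrm{tr}\,N=0$ have a solution space of dimension $n-1$, in both characteristics. Hence $\mathbf X'=p^{-1}(\mathbf Y')$ is a vector bundle over $\mathbf Y'$. Its complement has codimension $\ge2$ by theorem \ref{t:local}(i). Let $j$ and $j'$ be the inclusions of $\mathbf X'$ and $\mathbf Y'$.

Scaling the matrices $N$ contracts $\mathbf X$ onto $\mathbf Y$, and $Rj_*\mu_2$ is equivariant for this action of $\mathbb G_m$. The contraction principle for equivariant \'etale sheaves, cf.\ \cite[\S2]{Ric}, gives
$$i^*Rj_*\mu_2\simeq Rp_*Rj_*\mu_2\simeq Rj'_*\mu_2.$$
\'Etale covers of a local complete intersection extend across closed subsets of codimension $\ge3$, by \cite[X 3.4]{SGA2}. So $R^1j'_*\mu_2=0$, and $R^1j_*\mu_2$ has zero stalk at our point.

Let $U\subset\Spec R$ be the preimage of $\mathbf X'$. The morphism $\Spec R\to\mathbf X$ is regular, so $Rj_*$ commutes with this base change, by smooth base change and Popescu's theorem. As $R$ is normal, we obtain $H^1(U,\mu_2)=H^1(\Spec R,\mu_2)$. By Kummer theory $\mathrm{Pic}(U)[2]$ comes from $\mathrm{Pic}(R)=0$. Finally $U$ is regular with complement of codimension $\ge2$, so $\mathrm{Pic}(U)$ is the class group of $R$.
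\end{proof}

\section{Monodromy and patching}

We now assume the hypotheses of theorem \ref{t:main}. The statements of \S\ref{s:typ} and \S\ref{s:mono} also hold after adding Taylor--Wiles level structure.

\subsection{Typicity}\label{s:typ}

Each system of eigenvalues in $H_j[1/l]$ has a conjugate self-dual Galois representation $r$ lifting $\bar r$. It is compatible with the local Langlands correspondence, and crystalline at $l$ with Hodge--Tate weights $0,\dots,n-1$. It is of Steinberg type at $v_1,\dots,v_j$ and unipotently ramified at the other $v_i$. These representations glue to one with values in the Hecke algebra. For all this see \cite{HT}, \cite{TY}, \cite[\S\S3.3, 3.4]{CHT}, \cite{La} and \cite{Ca}.

Let $j$ be odd. The abelianization of the projective image of $\bar r$ has order dividing $n$, and $n<l-1$. So there is a place $w$, above a completely split prime, with $\bar r(\Frob_w)$ scalar and $q_w\not\equiv1\bmod l$. No ratio of eigenvalues at $w$ equals $q_w$. By \cite{Bo1}, see also \cite{Ko}, the cohomology of $\Sh_j$ localized at $\mf$ is then torsion free and concentrated in degree $n-1$.

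We next argue as in \cite[\S4.2]{Bo2}. By \cite[VII.1.8, VII.1.9]{HT}, the Galois constituents of an eigenspace are copies of $r^\vee$, up to a character given by the action of the centre. This character is unramified at $\Sigma\cup\Sigma^c$, and we twist it away. Since $\bar r$ is not induced and the Hodge--Tate weights are distinct, $r$ is strongly irreducible. The eigenspace is then semisimple by \cite[theorem 2.20]{FN}. By \cite[proposition 5.4]{Sc} we obtain, over the Hecke algebra,
\begin{equation}\label{e:typ}
H_j\simeq H_j'\otimes r^\vee .
\end{equation}
For $j$ even we put $H'_j=H_j$.

\subsection{The deepest stratum}\label{s:mono}

Let $a$ be odd and $b=a\pm1$, both in $[0,s]$. Let $v=v_{\max(a,b)}$ be the place where $G_a$ and $G_b$ differ. For a suitable $w\in\{v,v^c\}$, the variety $\Sh_a$ has a projective strictly semistable model over the maximal unramified extension of $\OC_{F_w}$. Let $Y^{(i)}$ be the disjoint union of the $i$-fold intersections of the components of its special fibre. Then
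\begin{equation}\label{e:stratum}
Y^{(n)}\simeq\Sh_b,
\end{equation}
compatibly with levels and Hecke operators away from the residue characteristic of $v$. More precisely:
\begin{itemize}
\item If $b=a+1$, the level at $v$ is Iwahori. The model is that of \cite[\S3]{TY}, and $Y^{(n)}$ is its supersingular locus, uniformized in \cite[theorem 6.30]{RZ}; see also \cite[\S5.1]{Bo2}. The two choices of $w$ give the two invariants $\pm1/n$ at $v$, and we take the one which gives $G_b$.
\item If $b=a-1$, the division algebra has invariant $1/n$ at one of $v,v^c$, and we take this place. The model is uniformized by Drinfeld's formal upper half space and the group $G_b$, cf.\ \cite[theorem 6.50]{RZ} and \cite{Va}. The points of $Y^{(n)}$ correspond to the chambers of the building.
\end{itemize}

\begin{prop}\label{p:mono}
Let $N$ be the logarithm of a generator of the $l$-part of tame inertia at $w$.
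\begin{itemize}
\item[(i)] There are Hecke equivariant maps $H_a\xrightarrow{\varphi}H_b\xrightarrow{\psi}H_a$ with $\psi\varphi=N^{n-1}$.
\item[(ii)] A system of eigenvalues of Steinberg type at $v$ has the same multiplicity in $H'_a[1/l]$ and in $H_b[1/l]$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Use the weight spectral sequence with coefficients in $O$, cf.\ \cite[corollary 2.8]{Sa}. Its extreme terms $E_1^{1-n,2n-2}$ and $E_1^{n-1,0}$ are both $H^0(Y^{(n)})$, once we trivialize the Tate twist by the chosen generator $\sigma$. The operator $(\sigma-1)^{n-1}=N^{n-1}$ induces the identity between them. We take for $\varphi$ and $\psi$ the two edge maps, and use (\ref{e:stratum}).

(ii) On an eigenspace of Steinberg type, the Frobenius weights are $n$ integers spaced by $2$, with equal multiplicities. They lie in $[0,2n-2]$. So the multiplicity in $H'_a[1/l]$ is the multiplicity in the weight zero part of the cohomology. That part is the cokernel of $H^0(Y^{(n-1)})\to H^0(Y^{(n)})$. It remains to see that the system does not occur in $H^0(Y^{(n-1)})$.

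If $b=a-1$, this group consists of forms on $G_b$ for parahoric levels at $v$ strictly larger than the Iwahori. A twisted Steinberg representation has no such invariants.

If $b=a+1$, then $Y^{(n-1)}$ is homeomorphic to $n$ copies of the one dimensional closed Newton stratum in hyperspecial level at $v$. The Newton strata of dimension $\ge2$ are smooth and affine, cf.\ \cite{Bo1}, so they have no $H^0_c$ or $H^1_c$. The closed stratum thus has the same $H^0$ as the Shimura variety, and this vanishes after localization at $\mf$.
\end{proof}

\subsection{Patched modules}

For $v\in\Sigma$, the unipotently ramified liftings of $\bar r|_{G_{F_v}}$ are parametrized by a completion of the scheme $X_v^{\mathrm{un}}$ attached to $q_v$. Since $\bar r$ is unramified, the completion is taken at a point where $N=0$. The Fontaine--Laffaille lifting rings at $l$ are formally smooth. So the patched ring $R_\infty$ is a completed local ring of the product of $\prod_vX_v^{\mathrm{un}}$ with an affine space. It is reduced and equidimensional.

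\begin{prop}\label{p:patch}
There are a power series ring $S_\infty$ over $O$ with augmentation ideal $\mathfrak a$, a map $S_\infty\to R_\infty$, and $R_\infty$-modules $M_0,\dots,M_s$, with the following properties.
\begin{itemize}
\item[(i)] We have $\dim S_\infty=\dim R_\infty$. Each $M_j$ is finite free over $S_\infty$, and $M_j/\mathfrak aM_j\simeq H'_j$.
\item[(ii)] For $i\le j$, the ideal of $X_{v_i}$ in $X_{v_i}^{\mathrm{un}}$ kills $M_j$.
\item[(iii)] For $a,b,v$ as in \S\ref{s:mono}, there are $R_\infty$-linear maps
$$M_a\otimes V\xrightarrow{\varphi}M_b\xrightarrow{\psi}M_a\otimes V$$
whose composite is $N_v^{n-1}$ or its transpose.
\item[(iv)] The Iwahori--Hecke algebra $\mathcal H_v$ at $v\in\Sigma$ acts $R_\infty$-linearly on $M_0$. Its centre acts through the characteristic polynomial of Frobenius.
\item[(v)] There is an $R_\infty$-linear isomorphism $M_0\simeq\Hom_{S_\infty}(M_0,S_\infty)$. It is equivariant for an anti-involution of $\mathcal H_v$ which fixes the sign idempotent $\epsilon$ of the finite Hecke algebra.
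\end{itemize}
\end{prop}

\begin{proof}
The image of $\bar r$ is big by \cite[lemma 2.5.6]{CHT}. Choose Taylor--Wiles sets $Q$ as in \cite[\S3.5]{CHT}, the same for all $j$. The levels at $w\in Q$ are the parahoric of type $(n-1,1)$ and its subgroup with quotient the $l$-part of $\Fm_{q_w}^\times$. We localize at the chosen eigenvalue of the operator attached to $\mathrm{diag}(1,\dots,1,\varpi_w)$. The localized cohomology lies in a single degree, so the modules $H'_j(Q)$ are free over the group ring of diamond operators, with coinvariants $H'_j$.

We add framings and patch along one ultrafilter, as in \cite[\S9]{Sc} and \cite[\S4]{Ma1}. This construction is functorial. It gives (i), and it carries (ii) and (iv) over from local-global compatibility at finite level. Property (iii) comes from proposition \ref{p:mono}(i) and (\ref{e:typ}), because $r^\vee|_{G_{F_w}}$ is an unramified twist of $r|_{G_{F_v}}$ or of its dual.

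For (v) we use the pairing of \cite[\S5.2]{CHT}. Conjugation of matrix entries is an automorphism $c$ of $G_0$, equal to $g\mapsto{}^tg^{-1}$ at split places. If $K'$ is the level, choose $h\in G_0(\Am^\infty_{F^+})$ with $h^{-1}K'^ch=K'$. We take $h$ to be the long Weyl element at $\Sigma$ and diagonal at $Q$. Put
$$\langle f,f'\rangle=\sum_{g\in G_0(F^+)\backslash G_0(\Am^\infty_{F^+})/K'}\frac{f(g)f'(g^ch)}{\sharp\,(G_0(F^+)\cap gK'g^{-1})}.$$
This pairing is perfect, as the denominators are prime to $l$. At a split place, the adjoint of a double coset is its transpose conjugated by $h$. So the unramified operators, the diamond operators and the operators at $Q$ are self-adjoint, and so is $\epsilon$. Hence $H_0(Q)$ is self-dual over $O$, and therefore over the group ring. These isomorphisms patch.
\end{proof}

\section{Proof of the multiplicity formula}

Let $R=R_\infty/\mathfrak q$ be the quotient corresponding to $\prod_vX_v$. It is a normal Cohen--Macaulay domain, and $\mathfrak q$ is a minimal prime. We keep the notation $Z_{v,i}$, $Z_v$, $\PC_v^\pm$ for the pullbacks to $R$.

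Let $\pf$ be a height one prime of $R$. If $\pf$ lies in no $Z_v$, then every $N_v$ is regular at $\pf$, and $R_{\infty,\pf}=R_\pf$. Otherwise $\pf$ has characteristic zero and lies in exactly one $Z_{v,i}$. Near $\pf$, the eigenvalues $\beta_1,\dots,\beta_n$ of $\Phi_v$ are then distinct, and the equations of $X_v^{\mathrm{un}}$ are $(\beta_{j+1}-q_v\beta_j)N_j=0$. The $N_j$ with $j\ne i$ are units, so
\begin{equation}\label{e:node}
\widehat R_{\infty,\pf}\simeq\kappa[[t,u]]/(tu),\qquad t=\beta_{i+1}-q_v\beta_i,\quad u=N_i,
\end{equation}
where $\kappa$ is the residue field. The ring $R$ is the branch $t=0$.

\begin{defin}
For a maximal Cohen--Macaulay $R_\infty$-module $M$ of rank one at $\mathfrak q$, let $M^\flat=M[\mathfrak q]$, and let $M^\sharp$ be the reflexive hull of $M/\mathfrak qM$. The natural map $M^\flat\to M^\sharp$ is injective. It is an isomorphism at the height one primes outside the $Z_v$. At a prime of $Z_v$ its image contains $uM^\sharp$, because $tu=0$. We say that $M$ is \emph{glued at $v$} if the image equals $uM^\sharp$ at every prime of $Z_v$.
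\end{defin}

\subsection{Level raising}

We enlarge $O$ so that the components of the local lifting rings are geometrically irreducible.

\begin{lem}\label{l:rank}
\begin{itemize}
\item[(i)] Each $M_j$ has rank one at $\mathfrak q$.
\item[(ii)] Consider a component of $\Spec R_\infty$ on which $N_v$ has generic Jordan type $(i,n-i)$ and the other $N_{v'}$ are generically regular. On it, $M_0$ has rank $\binom ni$ and $\epsilon M_0$ has rank one.
\end{itemize}
\end{lem}

\begin{proof}
We use \cite[theorem 4.4.1]{BLGGT}. It applies because $l>2(n+1)$, $\zeta_l\notin F$, $\bar r|_{G_{F(\zeta_l)}}$ is irreducible, and Fontaine--Laffaille lifts are potentially diagonalizable. It provides a conjugate self-dual cuspidal $\pi$ lifting $\bar r$, whose Galois representation lies on any prescribed components at $\Sigma$. We can take $\pi$ cohomological for trivial coefficients and unramified elsewhere, using \cite{Ca} at $l$.

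By \cite[theorems 5.4, 5.9]{La}, $\pi$ descends to $G_0$ with multiplicity one. So it defines a point of the prescribed component of $\Spec R_\infty[1/l]$, and the fibre of $M_0$ there is the tensor product over $\Sigma$ of the spaces of Iwahori invariants of the $\pi_{v}$. As these representations are generic, the point is regular and has the generic Jordan type of its component, by \cite[lemmas 1.3.2, 1.3.4]{BLGGT}. The modules $M_j$ are thus free at this point.

In case (ii), $\pi_v$ is induced from unramified twists of $\St_i$ and $\St_{n-i}$, which gives the stated dimensions. On the component $R$ we find that $M_0$ has rank one. Proposition \ref{p:mono}(ii) transfers this to every $M_j$.
\end{proof}

\subsection{The split group}

\begin{prop}\label{p:glued}
The module $M_0$ is glued at every $v\in\Sigma$.
\end{prop}

\begin{proof}
Let $M$ be the completion of $M_0$ at a prime of $Z_{v,i}$. It is a module over the ring (\ref{e:node}), and we may extend $\kappa$ to its algebraic closure. Suppose that $M^\flat=M^\sharp$. The kernel of $M\to M^\sharp$ is $M[u]$, so $M=M[t]\oplus M[u]$. Put $P=M[u]$. It is an $\mathcal H_v$-module, free over $\kappa[[t]]$. The ring (\ref{e:node}) is Gorenstein, so proposition \ref{p:patch}(v) shows that $P$ is self-dual over $\kappa[[t]]$.

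We first identify $P[1/t]$, over an algebraic closure of $\kappa((t))$. Its central character consists of two segments, of lengths $i$ and $n-i$, whose ratio is not a power of $q_v$. Every irreducible module with this central character is induced from a module for $\GL_i\times\GL_{n-i}$, so its dimension is divisible by $\binom ni$. By lemma \ref{l:rank}(ii), $P[1/t]$ is therefore induced from a character. It contains a sign vector, so it comes from twists of $\St_i$ and $\St_{n-i}$.

At $t=0$ the two segments are juxtaposed. By the Brauer--Nesbitt theorem and \cite{Ze}, $P/tP$ has length two. One constituent is a twisted Steinberg character, and the other is killed by $\epsilon$. The duality fixes $\epsilon$, so it preserves each constituent. The Steinberg character is thus both a submodule and a quotient, and $P/tP$ splits.

Lift to $P$ a basis adapted to this splitting. The off-diagonal blocks of the action of $\mathcal H_v$ are divisible by $t$. So the diagonal entry corresponding to the Steinberg character defines a character $\mathcal H_v\to\kappa[t]/(t^2)$. It sends each generator $T_j$ to $-1$, because $(T_j+1)(T_j-q_v)=0$ and $q_v+1$ is invertible. By the Bernstein relations its central character is a single segment. The $\beta_j$ are distinct modulo $t$, so this means that $\beta_{i+1}\equiv q_v\beta_i\bmod t^2$. This contradicts the definition of $t$.
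\end{proof}

\begin{cor}\label{c:base}
The divisor class of $M_0^\sharp$ is trivial.
\end{cor}

\begin{proof}
The ring $R$ is finite over $S_\infty$, since it lies in the support of $M_0$. Self-duality gives
$$M_0^\flat\simeq\Hom_{S_\infty}(M_0/\mathfrak qM_0,S_\infty)\simeq\Hom_R(M_0^\sharp,\omega_R).$$
By theorem \ref{t:local}(ii), $[M_0^\sharp]+[M_0^\flat]=-\sum Z_v$. By proposition \ref{p:glued}, $[M_0^\sharp]-[M_0^\flat]=\sum Z_v$. Hence $2[M_0^\sharp]=0$, and proposition \ref{p:two} applies.
\end{proof}

\subsection{Proof of the induction}

\begin{prop}\label{p:ind}
For $0\le j\le s$, the module $M_j$ is glued at $v_i$ for all $i>j$. Moreover, for suitable signs,
$$[M_j^\sharp]=\sum_{i\le j}[\PC_{v_i}^{\pm}].$$
\end{prop}

\begin{proof}
The case $j=0$ has just been proved. Assume the statement for $j<s$. Write $\{j,j+1\}=\{a,b\}$ with $a$ odd, and let $v=v_{j+1}$. We suppose that $\psi\varphi=N_v^{n-1}$ in proposition \ref{p:patch}(iii); in the other case the two signs are exchanged.

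\emph{Step 1: the gluing persists.} Let $\pf$ be a prime of $Z_{v_i}$ with $i>j+1$. Then $N_v$ is regular at $\pf$, so some entry of $N_v^{n-1}$ is a unit in $R_{\infty,\pf}$. The corresponding components of $\varphi$ and $\psi$ make $M_{a,\pf}$ a direct summand of $M_{b,\pf}$. By lemma \ref{l:rank}(i), the complement has rank zero at $\mathfrak q$. So the inclusions $M^\flat\subset M^\sharp$ for $M_a$ and $M_b$ are isomorphic at $\pf$, and $M_{j+1}$ is glued at $v_i$.

\emph{Step 2: the class.} At $\mathfrak q$, the module $M_b$ has rank one. So $\varphi$ has the same kernel there as $N_v^{n-1}$, and $\psi$ has the same image. At every height one prime of $R$, they therefore induce maps of free modules of rank one
$$M_a^\sharp\otimes L_1\xrightarrow{\ \bar\varphi\ }M_b^\sharp\xrightarrow{\ \bar\psi\ }M_a^\sharp\otimes L_n .$$
By (\ref{e:fact}), the effective divisors of $\bar\varphi$ and $\bar\psi$ add up to the reduced divisor $Z_v$. At a prime of $Z_v$, the module $M_{j+1}$ is killed by $\mathfrak q$, by proposition \ref{p:patch}(ii). So any map from it to $M_j$ lands in $M_j^\flat=uM_j^\sharp$. There are two cases.
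\begin{itemize}
\item If $j=a$, then $\bar\psi$ vanishes along $Z_v$. So $\bar\varphi$ is an isomorphism in codimension one, and $[M_{j+1}^\sharp]=[M_j^\sharp]+[\PC_v^+]$.
\item If $j=b$, then $\bar\varphi$ vanishes along $Z_v$. So $\bar\psi$ is an isomorphism in codimension one, and $[M_{j+1}^\sharp]=[M_j^\sharp]-[L_n]=[M_j^\sharp]+[\PC_v^-]$.\qedhere
\end{itemize}
\end{proof}

\subsection{The multiplicity}

By proposition \ref{p:patch}, $M_s$ is a maximal Cohen--Macaulay $R$-module, so it is reflexive and equals $M_s^\sharp$. The sheaves $\PC_v^\pm$ are $O$-flat and maximal Cohen--Macaulay by theorem \ref{t:local}. The pullback of their external tensor product is therefore also a reflexive $R$-module of rank one. The two modules have the same class by proposition \ref{p:ind}, so they are isomorphic. This proves theorem \ref{t:patched}.

Taking fibres at the closed point and using theorem \ref{t:local}(iii), we find
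$$\dim_\Fm H'_s/\mf H'_s=\prod_{v\in\Sigma}\nu_v.$$
By (\ref{e:typ}), the dimension of $H_s/\mf H_s$ is this number for $s$ even, and $n$ times this number for $s$ odd.

Finally let $\mf^c$ be the ideal attached to the conjugate representation $\bar r^c$. This is a cyclotomic twist of $\bar r^\vee$, so it satisfies our hypotheses with the same $\nu_v$. By Poincar\'e duality and \S\ref{s:typ}, the space $H^d(\Sh,\Fm)[\mf]$ is dual to $H^d(\Sh,O)/\mf^c$. The formula above, applied to $\mf^c$, proves theorem \ref{t:main}.\qed

\end{document}
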